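# Tight bounds on the excluded minors for treewidth at most $k$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the largest excluded minor for graphs of treewidth at most $k$ has $2^{\Theta(k)}$ vertices, and that there are $2^{2^{\Theta(k)}}$ such excluded minors. Lagergren's upper bound on their size was doubly exponential in $k^5$.

For the lower bounds, we attach a binary tree to three cliques so that every tree decomposition has to select a leaf, and may select any of them. For the upper bounds, we show that each vertex of an excluded minor can be identified with $O(k)$ questions, each with a bounded number of answers. The key step is that an excluded minor cannot contain eight consecutive well-linked sections of a certain kind, whatever the value of $k$.

## 1 Introduction

The treewidth of a graph tells how small the pieces can be when the graph is assembled along a tree. It does not increase under taking minors. The graphs of treewidth at most $k$ are thus characterised by their *excluded minors*: the graphs of treewidth greater than $k$ whose proper minors all have treewidth at most $k$. There are finitely many of them [15]. The only one is the triangle for $k=1$, and $K_4$ for $k=2$; there are four for $k=3$ [1, 16].

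Doumane, Humeau and Pous [9] analysed the structure of graphs of treewidth at most three in order to axiomatise them. They conclude by proposing a motivation for extending their analysis: understanding the excluded minors for arbitrary $k$. Two basic questions about those graphs are how large and how numerous they are. Write $f(k)$ for the largest number of vertices of an excluded minor, and $g(k)$ for the number of excluded minors up to isomorphism.

Lagergren [13] proved $f(k)\le 2^{2^{O(k^5)}}$, and we know of no published superpolynomial lower bound. Gupta, Kaller and Shermer [11] proved $g(k)\ge 2^{\Omega(k\log k)}$. More is known for neighbouring questions. Excluded minors for matroid branchwidth have at most exponential size [10], and some trees of exponential size are excluded minors for pathwidth [18]. Minors of polynomial size suffice to preserve treewidth up to a polylogarithmic factor [5].

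We answer both questions up to the constants in the exponents.

**Theorem 1.1.** *We have $f(k)=2^{\Theta(k)}$ and $g(k)=2^{2^{\Theta(k)}}$. More precisely, for $k\ge 18$,*
$$3\cdot 2^{\lfloor k/8\rfloor-1}\le f(k)\le 17^{250(k+1)}
\qquad\text{and}\qquad
2^{2^{\lfloor k/9\rfloor-1}-O(k^2)}\le g(k)\le 2^{f(k)^2}.$$

The last inequality is immediate. It also follows that exhaustive search lists the excluded minors in time $2^{2^{O(k)}}$, which is optimal up to the hidden constant.

For the lower bounds (Section 3), we use three cliques. Every tree decomposition has a bag in the middle of them, and we force this bag to make $d=\Theta(k)$ independent binary choices. These choices spell the address of a leaf in a binary tree of depth $d$. The decomposition can then cut off the subtrees hanging from the branch to that leaf, but it needs one vertex too many at the leaf itself. Since any leaf can be selected, all of them must survive in an excluded minor. Encoding choices in the bag between three cliques is also the idea behind Bonnet's hardness proof for treewidth [4].

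For the upper bound, we search for an unknown vertex of an excluded minor (Section 4). We maintain a region containing that vertex, and disjoint paths through this region. In many situations, a few questions suffice to decrease a potential whose initial value is $O(k)$ (Section 5). Otherwise we slice the region along a chain of minimum cuts, as in [14]. Such a chain may be long, and asking for a position in it would be too expensive. We show that the chain can be covered by seventeen intervals in each of which progress is possible (Section 6). This rests on a replacement argument, Proposition 6.1, which is the heart of the proof.

Several ingredients are borrowed. Decompositions whose small bags need only cover a set of terminals come from Korhonen and Lokshtanov [12]. Pulling vertices towards a bag along disjoint paths is used there and in [2]. Increasing a flow by a bounded number of guesses is the principle behind important separators [7]. Doing all the work at a node with enough room is the idea behind typical sequences [3], and chains of well-linked sections resemble path-of-sets systems [6].

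## 2 Graphs, brambles

Graphs are finite and simple; see [8] for standard notions. A minor of a graph is represented by disjoint connected *branch sets*, one for each of its vertices.

A *tree decomposition* is a tree $T$ with a *bag* $X_t$ of vertices for each node $t$. Every edge must be contained in a bag, and the bags containing a given vertex must form a non-empty subtree. Throughout the paper, a bag is *small* if it has at most $k+1$ vertices. A graph has treewidth at most $k$ when it has a tree decomposition with only small bags.

Every clique is contained in a bag. A connected set meeting two bags meets all bags between them. We may *subdivide* an edge $tt'$ of $T$ by a new node with bag $X_t\cap X_{t'}$.

The *branches at $t$* are the components of $T-t$. For $t\neq t'$, a vertex is *hidden from $t'$ at $t$* if it occurs neither in $X_t$ nor in the branch at $t$ containing $t'$. To *pull* a vertex to $t'$ is to add it to $X_{t'}$ and to every bag at which it is hidden from $t'$. This extends its subtree by a path, so that we still have a tree decomposition.

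A *separation* is a pair $(P,Q)$ of sets covering all vertices, with no edge between $P\setminus Q$ and $Q\setminus P$. Its *order* is $|P\cap Q|$. Each edge of a tree decomposition induces a separation. A set $B$ is *well-linked* if $|P\cap Q|\ge\min(|B\cap P|,|B\cap Q|)$ for all separations $(P,Q)$.

A *bramble* is a family of non-empty connected sets of vertices, any two of which have a connected union. Every tree decomposition has a bag meeting all sets of a given bramble.

**Theorem 2.1** (Seymour and Thomas [17]). *A graph has treewidth greater than $k$ iff it has a bramble whose sets cannot all be met by $k+1$ vertices.*

## 3 Large excluded minors

Fix $d\ge1$ and $m\ge6$, and let $k=8d+m+2$. A *word* is a binary word of length at most $d$, and a *leaf* is a word of length $d$. We write $\varepsilon$ for the empty word. Let $M$ be a set of size $m$. For each leaf $\sigma$, fix a map $\chi_\sigma\colon M\to\{1,2,3\}$ taking each value at least twice.

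**Definition 3.1.** The graph $\Gamma$ has the following vertices:

- the elements of $M$, and two vertices $a_0,a_1$;
- for $1\le i\le d$ and $b\in\{0,1\}$, three pairs $A_{i,b}$, $Z_{i,b}$ and $S_{i,b}=\{s^1_{i,b},s^2_{i,b}\}$;
- for each word $x$, a pair $Y_x=\{y^1_x,y^2_x\}$;
- for each leaf $\sigma$, three *tips* $w^1_\sigma,w^2_\sigma,w^3_\sigma$.

Let $S=M\cup\bigcup_{i,b}S_{i,b}$. Two sets are *joined* when all edges between them are present. The edges of $\Gamma$ are as follows:

- the sets $\Omega_b=S\cup\{a_b\}\cup\bigcup_iA_{i,b}$ for $b\in\{0,1\}$, and $\Omega=\{a_0,a_1\}\cup Y_\varepsilon\cup\bigcup_{i,b}Z_{i,b}$, are cliques;
- $A_{i,0}$ is joined to $A_{i,1}$, and $Z_{i,b}$ is joined to $A_{i,b}\cup S_{i,b}$;
- for each word $xb$, of length $i$, $Y_{xb}$ is joined to $Y_x$, and $y^j_{xb}$ is adjacent to $s^j_{i,b}$ for $j=1,2$;
- $w^j_\sigma$ is joined to $Y_\sigma$, and is adjacent to those $s\in M$ with $\chi_\sigma(s)\ne j$.

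Given a leaf $\sigma=\sigma_1\cdots\sigma_d$, we write $\sigma^i$ for its prefix of length $i$. We set $b_i=1-\sigma_i$ and $x_i=\sigma^{i-1}b_i$, so that $x_i$ is the sibling of $\sigma^i$. Let
$$C_\sigma=M\cup\{a_0,a_1\}\cup\bigcup_{i=1}^d\big(S_{i,\sigma_i}\cup A_{i,\sigma_i}\cup Z_{i,b_i}\cup Y_{x_i}\big).$$
Let $E_\sigma$ consist of the tips of $\sigma$, the pairs $Y_{\sigma^0},\dots,Y_{\sigma^d}$, and the pairs $Z_{i,\sigma_i}$. The set $C_\sigma$ has $k$ vertices, and every edge leaving $E_\sigma$ ends in $C_\sigma$.

**Proposition 3.2.** *The treewidth of $\Gamma$ is greater than $k$.*

*Proof.* Take a tree decomposition and subdivide all edges, so that adjacent bags are comparable under inclusion. Choose nodes $t_0,t_1,t$ whose bags contain $\Omega_0,\Omega_1,\Omega$, and let $u_0$ be their median.

The bag $X_{u_0}$ contains every vertex lying in two of these cliques, hence $S\cup\{a_0,a_1\}$. There is no edge between $\Omega_0\setminus X_{u_0}$ and $\Omega_1\setminus X_{u_0}$. We can thus choose a leaf $\sigma$ such that $A_{i,\sigma_i}\subseteq X_{u_0}$ for all $i$. Let
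$$\Pi=M\cup\bigcup_i\big(S_{i,\sigma_i}\cup A_{i,\sigma_i}\cup Y_{x_i}\big).$$

Consider a node $u$ on the path from $u_0$ to $t$. Let $R_u$ consist of the vertices outside $X_u$ occurring in the branch at $u$ containing $t$, with $R_t=\emptyset$. Let $L_u$ consist of the other vertices outside $X_u$. There is no edge between $L_u$ and $R_u$; moreover $L_u$ avoids $\Omega$, and $R_u$ avoids $\Omega_0\cup\Omega_1$. We make two claims.

*(a) If $u=u_0$ or $L_u$ avoids $\Pi$, then $X_u$ has at least $k$ vertices outside $E_\sigma$.*

Indeed, $X_u$ contains $a_0$, $a_1$, $M$, and all pairs $S_{i,\sigma_i}$ and $A_{i,\sigma_i}$. For each $i$ it contains one of the joined pairs $A_{i,b_i}$ and $Z_{i,b_i}$. For all $i,j$ it contains $s^j_{i,b_i}$ or $y^j_{x_i}$. This makes $2+m+8d=k$ vertices.

*(b) If $u=t$ or $L_u$ meets $\Pi$, then $X_u$ has at least two vertices in $E_\sigma$.*

If $u=t$ then $Y_\varepsilon\subseteq X_u$. Otherwise let $z\in L_u\cap\Pi$; its neighbours avoid $R_u$.

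- If $z\in S_{i,\sigma_i}\cup A_{i,\sigma_i}$, then $Z_{i,\sigma_i}\subseteq X_u$.
- If $z\in M$, it is adjacent to two tips of $\sigma$. Either both are in $X_u$, or one is in $L_u$ and $Y_\sigma$ avoids $R_u$.
- If $z\in Y_{x_i}$, then $Y_{\sigma^{i-1}}$ avoids $R_u$.

It remains to treat the case where some $Y_{\sigma^i}$ avoids $R_u$. Take the least such $i$. This pair is $Y_\varepsilon$ or is joined to a vertex of $R_u$. So it also avoids $L_u$, and it lies in $X_u$.

Now let $u$ be the first node satisfying the hypothesis of (b). If $u=u_0$ then $|X_u|\ge k+2$. Otherwise (a) applies to its predecessor, and the larger of their two bags has at least $k+2$ vertices. ∎

**Proposition 3.3.** *For every leaf $\sigma$ and every $j\in\{1,2,3\}$, there is a tree decomposition of $\Gamma$ whose bags are all small except for one, namely*
$$\Xi_{\sigma,j}=C_\sigma\cup\{w^l_\sigma : l\ne j\}.$$
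*Moreover, deleting any edge between $M$ and a tip leaves a graph of treewidth at most $k$.*

*Proof.* We attach three paths of bags to the central bag
$$C=S\cup\{a_0,a_1\}\cup\bigcup_i(A_{i,\sigma_i}\cup Z_{i,b_i}),$$
which has $k$ vertices. We describe them by adding and removing vertices. A vertex is removed only once all its edges have been covered.

For each $b\in\{0,1\}$, one path starts with the bag $\Omega_b$. For each $i$ with $b_i=b$ in turn, add $Z_{i,b}\cup A_{i,1-b}$ and then remove $A_{i,b}$. These bags have at most $|\Omega_b|+2(d-1)+4=k+1$ vertices. The last one is included in $C$, and we attach it there.

The third path starts at $C$.

1. For $i=1,\dots,d$: add $y^1_{x_i}$, remove $s^1_{i,b_i}$, add $y^2_{x_i}$, and remove $s^2_{i,b_i}$. Then attach to the current bag a side tree covering everything below $x_i$. With $S'=M\cup\bigcup_{l>i}(S_{l,0}\cup S_{l,1})$, the side tree has a bag $S'\cup Y_x$ for each word $x$ extending $x_i$. It has a bag $S'\cup Y_x\cup Y_{xb}$ between those of $x$ and $xb$, and the bag of a leaf also receives its tips. These bags have at most $m+4d+5\le k$ vertices.

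   The removals are legitimate: apart from $x_i$, every word of length $i$ ending in $b_i$ extends some $x_l$ with $l<i$. At the end, the current bag is $C_\sigma$.
2. Add the two tips of $\sigma$ other than $w^j_\sigma$. This gives $\Xi_{\sigma,j}$.
3. Remove $\chi_\sigma^{-1}(j)$ in one step, add $w^j_\sigma$, remove the rest of $M$, add $Y_\sigma$, and remove the tips. These bags are small, and the last one has $k+2-m\le k-4$ vertices.
4. For $i=d,\dots,1$: add $Y_{\sigma^{i-1}}$, then remove $Y_{\sigma^i}\cup Y_{x_i}$.
5. Add all pairs $Z_{i,\sigma_i}$. This bag has $8d+4$ vertices and covers the remaining edges.

For the last statement, consider an edge $sw^l_\sigma$ with $s\in M$, and take $j=\chi_\sigma(s)$. On the third path, $\Xi_{\sigma,j}$ is the first bag containing $w^l_\sigma$ and the last one containing $s$. Once the edge is deleted, we can replace this bag by $\Xi_{\sigma,j}\setminus\{w^l_\sigma\}$ followed by $\Xi_{\sigma,j}\setminus\{s\}$. ∎

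By Proposition 3.2, some minor $G$ of $\Gamma$ is an excluded minor. Fix branch sets representing it.

**Proposition 3.4.** *Every vertex of $M$ forms a branch set on its own. The tips lie in pairwise distinct branch sets, which avoid $\Omega_0\cup\Omega_1$. In $G$, the branch set of $w^j_\sigma$ is adjacent to $s\in M$ iff $\chi_\sigma(s)\ne j$.*

*Proof.* Replacing each bag by the branch sets meeting it turns a decomposition of $\Gamma$ into one of $G$, whose bags cannot all be small. Hence the vertices of each $\Xi_{\sigma,j}$ lie in $k+2$ distinct branch sets.

A vertex of $M$ shares such a bag with each of its neighbours, which proves the first statement. A tip of $\sigma$ shares such a bag with each vertex of $C_\sigma$ and with each other tip of $\sigma$. Its branch set is therefore included in $E_\sigma$ and contains no other tip. This proves the second statement, and shows that the tip is the only vertex of its branch set with neighbours in $M$. Finally, all edges between $M$ and the tips must be used, by the last statement of Proposition 3.3. ∎

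*Proof of the lower bounds in Theorem 1.1.* With $d=\lfloor k/8\rfloor-1$ we have $m=k-8d-2\ge6$, and $G$ has at least $3\cdot2^d$ vertices.

Now take $d=\lfloor k/9\rfloor-1$, so that $m\ge d+7$. Consider the maps on $M$ which take the values $1,1,2,2,3,3$ on six fixed vertices $s_1,\dots,s_6$, and values in $\{1,2\}$ elsewhere. There are at least $2^{d+1}$ such maps, hence at least $2^{2^d}$ sets $\mathcal X$ of $2^d$ such maps. For each $\mathcal X$, assign its maps bijectively to the leaves, and choose $G$ as above.

We can recover $\mathcal X$ from $G$ and the partial map $\Omega_0\cup\Omega_1\to V(G)$ given by the branch sets. Outside the image of this map, the vertices with neighbours in $M$ are exactly the branch sets of tips. Amongst them, those not adjacent to $s_1$ correspond to the tips $w^1_\sigma$, and their neighbourhoods determine the maps $\chi_\sigma$.

We have $|\Omega_0\cup\Omega_1|=k$ and $|V(G)|=2^{O(k)}$. So each isomorphism class arises from at most $2^{O(k^2)}$ sets $\mathcal X$. ∎

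## 4 Outline of the upper bound

We no longer use the notation of Section 3.

**Convention 4.1.** From now on, $G$ is an excluded minor for treewidth at most $k$, and $\mathcal B$ is a bramble given by Theorem 2.1. The treewidth of $G$ is exactly $k+1$, so we may fix a set $W$ of $k+2$ vertices meeting all sets of $\mathcal B$.

The first lemma is how we shall reach contradictions. It lets us ignore the size of bags away from $W$.

**Lemma 4.2.** *No tree decomposition of $G$ has a subtree of small bags whose union contains $W$.*

*Proof.* Some bag $X_t$ meets all sets of $\mathcal B$. Each of these sets also meets $W$, hence a bag of the subtree. The bag of the subtree closest to $t$ thus meets all of them, and it cannot be small. ∎

**Lemma 4.3.** *For every vertex $v\notin W$, there is a partition $(L,S,R)$ of $V(G)$ such that $|S|\le k+1$, there is no edge between $L$ and $R$, and some path from $W\cap L$ to $W\cap R$ meets $S$ exactly in $v$.*

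*Proof.* Take a tree decomposition of $G-v$ with small bags, none included in an adjacent one. Add $v$ to all bags. Some bag $X$ meets all sets of $\mathcal B$, and no proper subset of $X$ does. So for each $x\in X$ there is $B_x\in\mathcal B$ with $B_x\cap X=\{x\}$.

Let $L$ be a component of $G-X$ meeting $B_v\cap W$. Let $S\subseteq X$ be its neighbourhood, and $R$ the remaining vertices. We have $v\in S$ since $B_v$ is connected. The set $S$ is also included in a bag adjacent to $X$. Hence there is some $x\in X\setminus S$, and $|S|\le k+1$.

The set $B_x$ is connected and avoids $S$, so it lies in $R$. The connected set $B_v\cup B_x$ meets both $W\cap L$ and $W\cap R$, and meets $S$ only in $v$. It contains the required path. ∎

Fix such a partition for each $v\notin W$. We describe a procedure which knows $G$ and $W$, and finds $v$ by asking questions. It may ask for the *colour* of a vertex, that is, whether it lies in $L$, $S$ or $R$. It may also present at most seventeen sets and ask for the first one containing $v$. All its choices are made by fixed rules from the answers received so far.

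The *boundary* $\partial H$ of a set $H\subseteq V(G)$ consists of its vertices which lie in $W$ or have a neighbour outside $H$. A directed path has a *start* and a *finish*, which are its *ends*. It is *trivial* if it has a single vertex.

**Definition 4.4.** A *state* consists of a set $H$ containing $v$, a set $F\subseteq H$ of *known* vertices whose colours have been asked, and a set $\mathcal P$ of disjoint directed paths in $G[H]$, called *strands*. We require that:

1. every vertex of $\partial H$ is known or is an end of a strand;
2. every known vertex of $S$ forms a trivial strand.

Let $B^-$ consist of the starts of strands and the known vertices of $L$. Let $B^+$ consist of the finishes of strands and the known vertices of $R$. We have $\partial H\subseteq B^-\cup B^+$.

The *cost* of a state is the least $c$ such that some tree decomposition of $G[H]$ has a path of bags of size at most $c$, going from a bag containing $B^-$ to a bag containing $B^+$. We call this path the *spine*; the other bags are unconstrained. The cost is at most $|B^-\cup B^+|$. Adding a vertex to $B^-$, to $B^+$, or to both increases it by at most one.

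We expect strands to go from $L$ to $R$, but we cannot afford to check all their ends. An *error* is a start in $R$ or a finish in $L$. A strand without errors meets $S$. The *potential* of a state of cost $c$ is
$$\Psi=60\mu-6|\mathcal P|+c,\qquad\text{where}\qquad \mu=|S\cap H|+|(S\cap H)\setminus F|+\#\text{errors}.$$
Since $|\mathcal P|\le\mu$, we have $\Psi\ge0$. The potential only serves in the analysis: the procedure need not know it.

Let $H'\subseteq H$ contain $v$. Suppose that each strand meets $H'$ in a possibly empty subpath, and that each vertex of $\partial H'$ is known or is an end of such a subpath. The *restriction* to $H'$ is the state made of $H'$, $F\cap H'$, and the non-empty subpaths.

**Lemma 4.5.** *A restriction increases neither the cost nor $60\mu-6|\mathcal P|$.*

*Proof.* For the cost, contract the removed segments of the surviving strands onto their new ends, and delete the other vertices outside $H'$. Applying this to all bags turns a spine for the old state into one for the new state.

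If a start becomes an error, then the removed initial segment contains a vertex of $S$, which leaves $H$. The same holds for finishes. So new errors are compensated in $\mu$. A strand which disappears takes with it an error or a vertex of $S$, and thus decreases $\mu$ by at least one. ∎

A *cut* of a state is a separation $(P,Q)$ of $G[H]$ with $B^-\subseteq P$ and $B^+\subseteq Q$. Its order is at least $|\mathcal P|$, and it is *tight* in case of equality. We order cuts by setting $(P,Q)\le(P',Q')$ when $P\subseteq P'$ and $Q\supseteq Q'$. The least and greatest cuts are $(B^-,H)$ and $(H,B^+)$; we call them *extreme*.

**Definition 4.6.** A state is *ready* if at least one of the following holds:

- **R1.** some trivial strand is not a known vertex of $S$;
- **R2.** every tight cut is extreme;
- **R3.** all vertices of $B^-\cup B^+$ are ends of strands, and this set is not well-linked in $G[H]$.

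Readiness and cost depend only on information available to the procedure. The next two lemmas are proved in Sections 5 and 6.

**Lemma 4.7** (Progress). *From a ready state in which $v$ is not known, one can reach a new state by asking some number $q\ge0$ of questions, in such a way that $\Psi$ decreases by at least $\max(1,q)$.*

**Lemma 4.8** (Covering). *In every state, one can cover $H$ by at most seventeen sets such that, whichever of them contains $v$, the restriction to it is defined, and is ready or has strictly smaller cost.*

*Proof of the upper bound in Theorem 1.1.* First ask for the colours of the vertices of $W$. Start with $H=V(G)$, $F=W$, and the trivial strands on $W\cap S$. Initially $\Psi\le120(k+1)+|W|\le122(k+1)$.

Then proceed in rounds. In each round, ask which set from Lemma 4.8 contains $v$, and restrict to it. If the cost has not decreased, apply Lemma 4.7.

As long as $v$ is not known, a round with $1+q$ questions decreases $\Psi$ by at least $\max(1,q)$. Since $\Psi\ge0$, the colour of $v$ is asked within the first $|W|+244(k+1)\le246(k+1)$ questions.

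The vertex about which a question is asked is determined by the previous answers. So there are at most $17^{246(k+1)}$ vertices outside $W$, and the bound follows. ∎

## 5 Ready states

To *inspect* a set $Z\subseteq H$, we ask for the colours of its vertices and of the ends of all strands meeting it. We add all these vertices to $F$ and discard these strands. We then make every known vertex of $S$ a trivial strand.

This takes at most $3|Z|$ questions and yields a state. It creates no error. It increases the cost by at most the number of questions, since only queried vertices may enter $B^-$ or $B^+$.

*Proof of Lemma 4.7.* We treat the three conditions in turn.

**Case R1.** The vertex of the given strand is an unknown vertex of $S$, or it is an error. Inspecting it takes one question and decreases $\mu$. So $\Psi$ decreases by at least $60-6-1$.

**Case R2, when R1 fails.** Suppose first that there is no tight cut. By Menger's theorem, $\mathcal P$ is not a maximum family of disjoint paths from $B^-$ to $B^+$. One step of flow augmentation gives such a family with one more path, in which all previous starts are still starts and all previous finishes are still finishes.

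We take this family as the new set of strands. Known vertices of $S$ remain trivial strands. The new start is in $F\cap L$ and the new finish is in $F\cap R$. Thus $B^-$, $B^+$ and $\mu$ are unchanged, and $\Psi$ decreases by $6$.

Suppose now that there is a tight cut, so that $\mathcal P$ is maximum. We claim that some strand is non-trivial. Otherwise, as R1 fails, all strands are known vertices of $S$, and $\partial H\subseteq F$. Take the path from Lemma 4.3, and its maximal subpath within $H$ containing $v$. The ends of this subpath are in $\partial H$, so they are known and differ from $v$. It thus goes from $F\cap L$ to $F\cap R$ and avoids all strands, which contradicts maximality.

Choose a non-trivial strand. Let $y,a$ be its first two vertices and $b,z$ its last two, in this order. Ask for their colours, with at most four questions.

- Suppose that $y,a\in L$ and $b,z\in R$. We add these vertices to $F$ and keep the strand. This adds $a$ to $B^-$ and $b$ to $B^+$, and increases the cost by at most two.

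  A tight cut of the new state would be a tight cut of the old one, hence one of its extreme cuts. But if the old $(B^-,H)$ is tight, then the old $B^-$ only contains starts, and misses $a$. Similarly, if the old $(H,B^+)$ is tight, then the old $B^+$ misses $b$. So the new state has no tight cut, and we augment as above. Altogether $\Psi$ decreases by at least four.
- Otherwise, either one of these vertices is in $S$, and it was not known, or the strand has an error. We inspect $\{y,a,b,z\}$, which needs no further question and decreases $\mu$. So $\Psi$ decreases by at least $60-6-4$.

**Case R3.** Let $B=B^-\cup B^+$. Take a separation $(P,Q)$ of $G[H]$ such that $X=P\cap Q$ is smaller than both $B\cap P$ and $B\cap Q$. Ask which side contains $v$; by symmetry, say $P$.

For a strand $\pi$, let $x(\pi)$ be the number of its vertices in $X$, and $e(\pi)\le2$ the number of its vertices in $B\cap Q$. The latter are its ends in $Q$. Call $\pi$ *lost* if it is included in $Q$ but not in $X$, and let $\ell$ be the number of lost strands.

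A strand which is not lost satisfies $x(\pi)\ge e(\pi)$. Indeed, either it is included in $X$, or it has a vertex in $P\setminus Q$ and must meet $X$ between this vertex and each end in $Q$. Call it *regular* in case of equality. A regular strand meets $P$ in a non-empty subpath, and its vertices in $X$ are ends of this subpath.

Let $x_0$ be the number of vertices of $X$ lying on a lost strand or on no strand. From $|X|<|B\cap Q|=\sum_\pi e(\pi)$ we get
$$x_0+\sum_{\pi\text{ not lost}}\big(x(\pi)-e(\pi)\big)<2\ell .$$
Thus $\ell\ge1$, and at most $3\ell$ strands are not regular, counting the lost ones. Let $Z$ consist of the vertices of $X$ outside the regular strands. A strand which is neither lost nor regular satisfies $x(\pi)\le3(x(\pi)-e(\pi))$. Hence $|Z|\le6\ell$.

Inspect $Z$, and then restrict to $P$. This restriction is defined: after the inspection, every strand is regular, trivial, or disjoint from $P$, and every vertex of $X$ is known or lies on a regular strand. All regular strands survive both operations.

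Each lost strand decreases $\mu$. If it has an error, this error disappears. Otherwise it has a vertex of $S$, which either leaves $H$ or lies in $Z$. In the latter case the strand is non-trivial, so this vertex was unknown and has become known. New errors only arise on regular strands, where they are compensated as in Lemma 4.5.

Altogether $\mu$ decreases by at least $\ell$, $|\mathcal P|$ decreases by at most $3\ell$, and the cost increases by at most $18\ell$. So $\Psi$ decreases by at least $24\ell$, and we have asked at most $1+18\ell$ questions. ∎

## 6 Strips

Consider a chain $(P_0,Q_0)<\dots<(P_n,Q_n)$ of cuts of a state, each of them tight or extreme. For $a<b$ we write
$$Y_a=P_a\cap Q_a,\qquad H[a,b]=Q_a\cap P_b,\qquad H(a,b)=H[a,b]\setminus(Y_a\cup Y_b).$$
The set $H(a,b)$ avoids $\partial H$. Hence it avoids $W$, and all its neighbours in $G$ lie in $H[a,b]$.

A strand meets the separator $Y_a$ of each tight cut exactly once, and it meets these separators in order. Therefore the restriction to $H[a,b]$ is defined when this set contains $v$, and it has $B^-=Y_a$ and $B^+=Y_b$. We write $c[a,b]$ for the cost of $H[a,b]$ with respect to these two sets. As in Lemma 4.5, it is at most the cost of the whole state.

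### 6.1 Eight sections

**Proposition 6.1.** *There is no chain $(P_0,Q_0)<\dots<(P_8,Q_8)$ of tight cuts such that:*

1. *the sets $Y_{i-1}\cap Y_i$ are all equal to the same set $U$;*
2. *each set $B_i=Y_{i-1}\cup Y_i$ is well-linked in $G[H[i-1,i]]$;*
3. *$c[3,4]\ge c[0,8]$.*

*Proof.* Suppose otherwise, and let $c=c[0,8]$. By the first condition, $Y_a\cap Y_b=U$ whenever $a\ne b$. For $a<i<b$, the set $H(a,b)$ is the disjoint union of $H(a,i)$, $Y_i\setminus U$ and $H(i,b)$.

Contract the part of each strand in $H[7,8]$ onto its vertex in $Y_7$, and delete the other vertices of $H[7,8]$. The last two cuts are distinct, so the resulting graph $G'$ has fewer vertices than $G$.

The graph $G'$ contains $G[H[0,7]]$. Identifying $Y_8$ with $Y_7$, it also contains $G_0=G-H(0,8)$, and its vertices outside $G_0$ are those of $H(0,7)$. Let $B=Y_0\cup Y_7$. All sets $B_i$ have the same size as $B$.

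Take a tree decomposition of $G'$ with small bags and maximum degree at most three. We shall turn it into a decomposition of $G$ contradicting Lemma 4.2.

**Step 1: a node for each section.** Let $1\le i\le7$. Orient each edge of the tree towards a side containing at least as many vertices of $B_i$ as the other side. Let $t_i$ be a node without outgoing edges.

Let $(P,Q)$ be the separation induced by any edge, with $t_i$ on the side of $Q$. Then $|B_i\cap P|\le|B_i\cap Q|$: this holds for the edges at $t_i$, and moving away from $t_i$ shrinks $P$ and enlarges $Q$. We apply well-linkedness, and subtract $|B_i\cap P\cap Q|$ from both sides. This gives
$$|B_i\cap(P\setminus Q)|\le|P\cap Q\cap H(i-1,i)|.\tag{1}$$

Now subdivide every edge. We claim that for $0\le a<i\le b\le7$ and every node $t\ne t_i$,
$$\#\{y\in Y_a\cup Y_b : y\text{ is hidden from }t_i\text{ at }t\}\le|X_t\cap H(a,b)|.\tag{2}$$

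Let $(P,Q)$ be induced by the original edge along which the path from $t$ to $t_i$ begins. Then $P\cap Q\subseteq X_t$, and the hidden vertices lie in $P\setminus Q$.

Following the strands forwards from $Y_a$ to $Y_{i-1}$, and backwards from $Y_b$ to $Y_i$, we get disjoint paths linking $Y_a\cup Y_b$ to $B_i$. Consider those starting at hidden vertices. Each of them ends in $B_i\cap(P\setminus Q)$, or meets $P\cap Q$ in a vertex of $H(a,b)\setminus H(i-1,i)$. Bounding the first kind by (1), we obtain (2).

**Step 2: a node with enough room.** Call a node *central* if it lies on the path between some $t_i$ and $t_j$, possibly equal. Call it *heavy* if $|X_t\cap H[0,7]|\ge|B|$.

For $t$ strictly between $t_1$ and $t_7$, let $Z_t$ consist of:

- the vertices of $Y_0\setminus U$ which lie in $X_t$ or are hidden from $t_1$ at $t$;
- the vertices of $Y_7\setminus U$ which lie in $X_t$ or are hidden from $t_7$ at $t$.

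We show that either some central node is heavy, or some node $t$ strictly between $t_1$ and $t_7$ satisfies
$$c+|Z_t|\le|X_t\cap H[0,7]|.\tag{3}$$
Assume that no central node is heavy.

*No three of the nodes $t_i$ coincide.* Suppose that three of them equal $t$. Amongst the three indices, choose $i$ minimising $|X_t\cap H(i-1,i)|$. Applying (1) to the at most three edges at $t$ gives
$$|B_i\setminus X_t|\le3\,|X_t\cap H(i-1,i)|\le|(X_t\cap H[0,7])\setminus B_i|.$$
So $t$ would be heavy.

*For $i<j<l$, the node $t_j$ lies on the path from $t_i$ to $t_l$.* Otherwise some subdivision node $t$ separates $t_j$ from both $t_i$ and $t_l$. At $t$, every vertex of $B_j\setminus X_t$ is hidden from $t_j$, or from both $t_i$ and $t_l$. Apply (2) to $t_i$ on $H(0,j-1)$, to $t_j$ on $H(j-1,j)$, and to $t_l$ on $H(j,7)$. These three sets are disjoint and avoid $B_j$. Hence $|B_j\setminus X_t|\le|(X_t\cap H[0,7])\setminus B_j|$, and the central node $t$ would be heavy.

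Thus $t_1,\dots,t_7$ appear in this order on a path, with $t_1\ne t_3$ and $t_5\ne t_7$. Choose a subdivision node $t^-$ between $t_1$ and $t_3$, and a subdivision node $t^+$ between $t_5$ and $t_7$.

Form an auxiliary decomposition of $G[H[3,4]]$ as follows: intersect all bags with $H[3,4]$, pull $Y_3$ to $t^-$, and pull $Y_4$ to $t^+$. Write $N_t$ for its bags. The path from $t^-$ to $t^+$ is a spine. By the third condition, it has a node $t$ with $|N_t|\ge c$. We prove (3) for this node; all hidden vertices below are taken at $t$.

If $t\ne t^-$, let $D^-$ be the set of vertices of $Y_0\cup Y_3$ hidden from $t_1$. If $t=t^-$, let $D^-$ consist of $Y_3\setminus X_t$ and the vertices of $Y_0\setminus U$ hidden from $t_1$. In both cases,
$$|D^-|\le|X_t\cap H(0,3)|.\tag{4}$$

In the first case this is (2). In the second case, let $h$ be the number of vertices of $Y_0\setminus U$ hidden from $t_1$. Every vertex of $Y_2\setminus X_t$ is hidden from $t_1$ or from $t_3$. Two applications of (2) thus give
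$$h+|Y_2\setminus X_t|\le|X_t\cap H(0,2)|+|X_t\cap H(2,3)|.$$
Adding $|X_t\cap(Y_2\setminus U)|$ to both sides yields
$$h+|Y_2\setminus U|+|U\setminus X_t|\le|X_t\cap H(0,3)|.$$
This implies (4), since $|Y_2|=|Y_3|$.

Define $D^+\subseteq Y_4\cup Y_7$ symmetrically, so that $|D^+|\le|X_t\cap H(4,7)|$. The sets $N_t$ and $Z_t$ are disjoint, and they avoid $H(0,3)\cup H(4,7)$. Their vertices outside $X_t$ all belong to $D^-\cup D^+$. Therefore $|N_t|+|Z_t|\le|X_t\cap H[0,7]|$, which proves (3).

**Step 3: putting the sections back.** Let $t$ be the node provided by Step 2. Delete $H(0,7)$ from all bags of the decomposition of $G'$, and pull $B$ to $t$. We obtain a tree decomposition of $G_0$.

Consider a node $u\ne t$. Since $t$ is central, some $t_i$ lies in the same branch at $u$ as $t$. By (2) with $a=0$ and $b=7$, the bag of $u$ has gained no more vertices than it has lost. So it is still small.

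If $t$ is heavy, its new bag is small as well. Attaching to it a new leaf with bag $H[0,8]$ gives a tree decomposition of $G$. The old nodes cover $W$, which contradicts Lemma 4.2.

Otherwise (3) holds. Take a tree decomposition of $G[H[0,8]]$ with a spine from $Y_0$ to $Y_8$ whose bags have size at most $c$. Add $(X_t\setminus H[0,7])\cup Z_t$ to all its bags, where vertices of $Z_t\cap Y_7$ are read as the corresponding vertices of $Y_8$. By (3), the bags of the spine are small.

Replace $t$ by this decomposition. Attach the branch containing $t_7$ to the last node of the spine, and the other branches to its first node.

Let us check that the bags containing a vertex of $B$ form a subtree. The set $U\cup Z_t$ lies in all bags of the spine. Any other vertex of $Y_0$ occurred only in the branch containing $t_1$, and it lies in the first bag. Symmetrically, any other vertex of $Y_8$ occurred only in the branch containing $t_7$, and it lies in the last bag. Finally, the edges of $G_0$ contained in $X_t$ are now contained in every bag of the spine.

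We thus have a tree decomposition of $G$. The spine and the old branches form a subtree of small bags covering $W$, which contradicts Lemma 4.2. ∎

### 6.2 Covering a chain

*Proof of Lemma 4.8.* If the state is ready, take the single set $H$. Otherwise, let $(P_0,Q_0)<\dots<(P_n,Q_n)$ be a maximal chain amongst the cuts which are tight or extreme. Its first and last cuts are the extreme ones, and $n\ge2$ since R2 fails.

We call the sets $H[i,i+1]$ *blocks*. They cover $H$. A tight cut $(P,Q)$ of the restriction to a block extends to the tight cut $(P_i\cup P,\,Q\cup Q_{i+1})$ of the whole state. By maximality, this is the $i$th or the $(i+1)$th cut of the chain, so that $(P,Q)$ is extreme. Hence restrictions to blocks satisfy R2 and are ready.

For $1\le a<b\le n-1$, call $H[a,b]$ *full* if the restriction to it is not ready and has the same cost as the whole state. Consider a full set.

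- Its trivial strands are the vertices of $Y_a\cap Y_b$, and $F\cap S$ lies in every separator. Since R1 fails, $Y_a\cap Y_b=F\cap S$.
- All vertices of $Y_a\cup Y_b$ are ends of its strands. Since R3 fails, $Y_a\cup Y_b$ is well-linked in $G[H[a,b]]$.

Set $i_0=1$. As long as possible, let $i_{j+1}$ be the least index such that $H[i_j,i_{j+1}]$ is full. By Proposition 6.1, this stops at some $i_r$ with $r\le7$.

Blocks are not full. So each $H[i_j,i_{j+1}]$ is covered by its last block and by $H[i_j,i_{j+1}-1]$, which is not full. If $i_r<n-1$, the set $H[i_r,n-1]$ is not full either.

Together with the first and last blocks, we get at most $2\cdot7+1+2=17$ sets covering $H$. The restriction to each of them is ready or has strictly smaller cost. ∎

This completes the proof of Theorem 1.1.

## 7 Conclusion and future work

The excluded minors for treewidth at most $k$ have at most exponential size, and there are doubly exponentially many of them. Both estimates are tight up to a constant factor in the top exponent.

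We have not tried to optimise these constants, and they are far apart. We do not know whether $f(k)^{1/k}$ converges.

A second question is algorithmic. The search of Section 4 locates one vertex of a separator with $O(k)$ bits. Suppose that one could describe in the same way all separators needed by some optimal decomposition. Dynamic programming, combined with the reduction in [12], might then compute treewidth in time $2^{O(k)}n^{O(1)}$. This would be optimal under the Exponential Time Hypothesis [4]. Our argument does not give this: its potential is not additive when the search continues in several regions sharing the same vertices.
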